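\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[A polynomial $U^4(G)$-inverse theorem]{A polynomial $U^4(G)$-inverse theorem with polylogarithmic exponent}
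\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inverse theorem with polynomial bounds for the Gowers $U^4$-norm on all finite abelian groups of exponent $m$. The degree of the polynomial bound is $O(\log^4m)$ in general and $O(\log^2p)$ for $\mathbf{F}_p^n$. We also show that it must grow at least as fast as $\log m$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The uniformity norms of Gowers~\cite{Gowers} measure how much a function on a finite abelian group $G$ resembles a polynomial phase. For $f:G\to\mathbf{C}$, put $\Delta_hf(x):=f(x)\overline{f(x+h)}$ and
\[
\|f\|_{U^s(G)}:=\big(\E_{x,h_1,\dots,h_s\in G}\Delta_{h_1}\cdots\Delta_{h_s}f(x)\big)^{1/2^s}.
\]
Write $\T:=\mathbf{R}/\Z$, $e(z):=e^{2\pi iz}$, and $\partial_hP(x):=P(x)-P(x+h)$. A map $P:G\to\T$ is a \textit{polynomial of degree at most $d$} if $\partial_{h_1}\cdots\partial_{h_{d+1}}P$ always vanishes. When $G$ has bounded exponent, the inverse problem is to show that a $1$-bounded $f$ with $\|f\|_{U^s(G)}\geq\delta$ correlates with $e(P)$ for some $P$ of degree at most $s-1$, and to find the size of the correlation.

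For $G=\mathbf{F}_p^n$, the case $s=3$ is due to Green and Tao~\cite{GT} and Samorodnitsky~\cite{Sam}. Polynomial bounds in this case follow from the work of Gowers, Green, Manners, and Tao~\cite{GGMT1,GGMT2}. The qualitative problem for all $s$ was solved in~\cite{BTZ,TZ1,TZ2}. For $s=4$ and $p\geq5$, the first bounds are due to Gowers and Mili\'cevi\'c~\cite{GM}, and Peluse~\cite{Peluse} found a shorter argument giving correlation $\exp(-C_p\delta^{-C_p})$. Mili\'cevi\'c obtained quasipolynomial bounds, first for $s=4$~\cite{Mil1} and then for all $s$ in high characteristic~\cite{Mil3}. Very recently, Green and Peluse~\cite{GP} obtained correlation $\gg_p\delta^{C_p}$ for $s=4$, with $C_p$ polynomial in $p$. They report a similar result for $p\geq5$ by Albinhassan, Kelbel, Mercuri, and Michalewski.

Less is known for other groups of bounded exponent, such as $(\Z/4\Z)^n$. Jamneshan, Shalom, and Tao~\cite{JST} proved a qualitative inverse theorem for all $s$. For $s=4$, Mili\'cevi\'c~\cite{Mil2} proved inverse theorems with quasipolynomial bounds for $(\Z/2^d\Z)^n$ and for groups of order coprime to $6$.

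In this paper we obtain polynomial bounds for the $U^4$-norm on every group of bounded exponent, with a power of $\delta$ that is only polylogarithmic in that exponent. For $m\geq2$, let $\nu=\nu(m)$ be the largest integer such that $p^\nu\mid m$ for some prime $p$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $m\geq2$, let $G$ be a finite abelian group with $mG=0$, and let $0<\delta\leq\frac12$. For every $1$-bounded $f:G\to\mathbf{C}$ with $\|f\|_{U^4(G)}\geq\delta$, there is a polynomial $P:G\to\T$ of degree at most $3$ such that
\[
\left|\E_{x\in G}f(x)e(P(x))\right|\geq\delta^{C(\nu\log m)^2}.
\]
\end{theorem}

As $\nu\leq\log_2m$, the power of $\delta$ is always $O(\log^4m)$. For $G=\mathbf{F}_p^n$ it is $O(\log^2p)$, in place of the power of $p$ in~\cite{GP}. If moreover $p\geq5$, then $e(P)$ is a constant multiple of a classical cubic phase~\cite[Lemma~1.7]{TZ2}, so the conclusion has the same form as in~\cite{Peluse}. Some growth in $m$ is necessary.

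\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ such that, for all $m\geq2$ and $n\geq1$, some $1$-bounded function $f$ on $G=(\Z/m\Z)^n$ satisfies $\|f\|_{U^4(G)}\geq10^{-n}$ and
\[
\left|\E_{x\in G}f(x)e(P(x))\right|\leq(Cm^{-1/32})^n
\]
for every polynomial $P:G\to\T$ of degree at most $3$.
\end{theorem}

Thus any bound of the shape $c_m\delta^{C_m}$ must have $C_m\gg\log m$. In particular, the best exponent for $\mathbf{F}_p^n$ lies between constant multiples of $\log p$ and $\log^2p$. We expect the former to be the truth, but have not been able to prove this.

Our proof follows the plan of Green and Peluse~\cite{GP}, and uses their covering lemma and the entropy method of~\cite{GGMT1,GGMT2}. We need these tools in arbitrary finite abelian groups and with absolute constants, so we prove them in full. We quote only standard sumset and entropy inequalities and Tao's noncommutative Balog--Szemer\'edi--Gowers theorem.

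\subsection*{Asymptotic notation}
Both $X=O(Y)$ and $X\ll Y$ mean that $|X|\leq CY$ for an absolute constant $C$. From here on, no implied constant depends on $G$ or $m$. Logarithms are natural, $L$ denotes a real number that is at least $1$, and all probability spaces are finite.

\section{Preliminaries and an outline of the proof}\label{sec:prelims}

We will deduce Theorem~\ref{thm:main} from three results in which the exponent of the group plays no role. The first is a Freiman--Ruzsa theorem for sets that expand little under all dilations. For $u\in\Z$, write $u\cdot A:=\{ua:a\in A\}$.

\begin{theorem}\label{thm:dilates}
Let $A$ be a nonempty subset of a finite abelian group with $|A-u\cdot A|\leq e^L|A|$ for every $u\in\Z$. Then there is a subgroup $\Lambda$ with $|\Lambda|\leq e^{O(L)}|A|$, some coset of which contains at least $e^{-O(L)}|A|$ elements of $A$.
\end{theorem}

Together with Bukh's bound for sums of dilates~\cite{Bukh}, whose short proof we recall, this allows the exponent $O(m^3)$ of~\cite{GGMT2} to be replaced by $O(\log m)$.

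\begin{corollary}\label{cor:PFR}
Let $A$ be a nonempty subset of a finite abelian group $G$ with $mG=0$, and suppose that $|A-A|\leq e^L|A|$. Then the conclusion of Theorem~\ref{thm:dilates} holds with $L\log m$ in place of $L$.
\end{corollary}
\begin{proof}
Put $D:=A-A$. The Pl\"unnecke--Ruzsa inequality and Ruzsa's covering lemma (see~\cite{TV}) give $D+D+D\subset D+E$ with $|E|\leq e^{O(L)}$. If $u\cdot D\subset D+E_u$, then both $2u\cdot D$ and $(2u+1)\cdot D$ lie in $D+E+2\cdot E_u$. By induction on the number of binary digits, $u\cdot D$ is covered by $e^{O(L\log m)}$ translates of $D$ for $1\leq u\leq m$. Hence $|A-u\cdot A|\leq e^{O(L\log m)}|A|$ for all $u$.
\end{proof}

The second result was proved by Green and Peluse~\cite[Proposition~3.1]{GP} for subspaces of $\mathbf{F}_p^n$, with constants polynomial in $p$.

\begin{theorem}\label{thm:cover}
Let $V$ and $V'$ be random subgroups of a finite abelian group that are independent conditionally on a (possibly constant) random variable $Z$. Let $\cE$ be an event of probability at least $e^{-L}$.
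\begin{enumerate}
\item If $V$ and $V'$ have order at most $e^L$ on $\cE$, then there is a subgroup $W$ of order $e^{O(L)}$, depending only on $Z$, with $\PP(\cE\text{ and }V\cap V'\leq W)\geq e^{-O(L)}$.
\item If $V$ and $V'$ have index at most $e^L$ on $\cE$, then there is a subgroup $Y$ of index $e^{O(L)}$, depending only on $Z$, with $\PP(\cE\text{ and }Y\leq V+V')\geq e^{-O(L)}$.
\end{enumerate}
\end{theorem}

Let $\Sym(G)$ be the group of symmetric bilinear forms $G\times G\to\T$. For $B\in\Sym(G)$, put $\ker B:=\{x:B(x,\cdot)=0\}$, and define the \textit{rank} of $B$ to be $\rk B:=\log[G:\ker B]$. Rank is subadditive. By a \textit{triple} we will mean an element $t=(a_1,a_2,a_3)\in G^3$ with $a_1+a_2+a_3=0$. The third result removes low-rank errors from additive relations.

\begin{theorem}\label{thm:removal}
Let $G$ be a finite abelian group and $M_1,M_2,M_3:G\to\Sym(G)$. Suppose that
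\[
c_t:=M_1(a_1)+M_2(a_2)+M_3(a_3)
\]
has rank at most $L$ for all $t$ in a set $\cT$ of at least $e^{-L}|G|^2$ triples. Then there are a subgroup $G_1$ of index $e^{O(L)}$ and maps $F_1,F_2,F_3:G\to\Sym(G_1)$, all of whose values have rank $O(L)$, such that
\[
c_t|_{G_1\times G_1}=F_1(a_1)+F_2(a_2)+F_3(a_3)
\]
for at least $e^{-O(L)}|G|^2$ triples $t\in\cT$.
\end{theorem}

We will also use the following form of Tao's theorem~\cite[Section~5]{Tao}.

\begin{theorem}\label{thm:BSG}
Let $\cB$ be a nonempty subset of a finite group, not necessarily abelian. Suppose that $g_1^{-1}g_2=g_3^{-1}g_4$ has at least $e^{-L}|\cB|^3$ solutions in $\cB$. Then there are $g_0\in\cB$ and a symmetric set $\cA$ containing the identity such that $|\cB\cap g_0\cA|\geq e^{-O(L)}|\cB|$ and $|\cA^j|\leq e^{O(jL)}|\cB|$ for all $j\geq1$.
\end{theorem}

Indeed, Tao finds an $e^{O(L)}$-approximate group $H$ of size at most $e^{O(L)}|\cB|$, a translate of which contains $e^{-O(L)}|\cB|$ elements of $\cB$. After conjugating $H$ this is a left translate, and we take $\cA=H^2$.

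Finally, we record a standard consequence of the Cauchy--Schwarz inequality. Inner products of functions on a group are always normalized as averages.

\begin{lemma}\label{lem:CS}
Let $v,v_1,\dots,v_N$ be vectors of norm at most $1$ with $|\langle v_i,v\rangle|\geq\gamma$ for all $i$. Then $|\langle v_i,v_j\rangle|\geq\gamma^2/2$ for at least a $\gamma^2/2$-proportion of the pairs $(i,j)$.
\end{lemma}
\begin{proof}
For suitable unimodular $c_i$ we have $\gamma^2\leq\|\E_ic_iv_i\|^2\leq\E_{i,j}|\langle v_i,v_j\rangle|$.
\end{proof}

The proof of Theorem~\ref{thm:main} runs as follows. Corollary~\ref{cor:PFR} gives a $U^3$-inverse theorem with exponent $O(\nu\log m)$, so many derivatives $\Delta_af$ correlate with quadratic phases $e(q_a)$. The bilinear forms of the $q_a$ satisfy many additive relations up to errors of low rank, and Theorem~\ref{thm:removal} removes these errors.

We then regard the pairs $(a,q_a)$ as elements of a nilpotent group of operators on $L^2(G)$, where many of them lie in an approximate subgroup. At the cost of one more factor of $\log m$, we replace this by a genuine abelian subgroup. The cubic polynomial is read off from a joint eigenfunction. This avoids having to decide which trilinear forms on $G$ can be integrated, so small primes need no separate treatment. It also avoids a final use of the $U^3$-inverse theorem, which would cost a third logarithm. The polynomial is at first defined on a coset of a subgroup, and extending it to $G$ costs the second factor of $\nu$.

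We carry this out in Section~\ref{sec:reduction}. Theorems~\ref{thm:dilates}, \ref{thm:cover}, and~\ref{thm:removal} are proved in Sections~\ref{sec:PFR}, \ref{sec:cover}, and~\ref{sec:finish}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

\section{Reduction to the removal of low-rank errors}\label{sec:reduction}

In this section we prove Theorem~\ref{thm:main} assuming the results stated in Section~\ref{sec:prelims}. Throughout, $mG=0$, the function $f:G\to\mathbf{C}$ is $1$-bounded, and $\widehat G$ is the group of homomorphisms $G\to\T$.

\begin{definition}
We say that $f$ is \textit{$(L,d)$-structured} if there are a subgroup $G_1$ of index at most $e^L$, an element $x_0\in G$, and a polynomial $P:G_1\to\T$ of degree at most $d$ with $|\E_{x\in G_1}f(x_0+x)e(P(x))|\geq e^{-L}$.
\end{definition}

As in~\cite{Mil2}, we extend polynomials by passing to a direct summand.

\begin{lemma}\label{lem:global}
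If $f$ is $(L,d)$-structured and $d\geq1$, then $|\E_{x\in G}f(x)e(P(x))|\geq e^{-(\nu+1)L}$ for some polynomial $P:G\to\T$ of degree at most $d$.
\end{lemma}
\begin{proof}
We claim that every subgroup $G_1$ contains a direct summand $G_2$ of $G$ with $[G:G_2]\leq[G:G_1]^\nu$. Suppose that $G_1\neq G$, and choose $\chi\in\widehat G$ of prime order $p$ vanishing on $G_1$. Write $G=\bigoplus_i\langle g_i\rangle$ with each $g_i$ of prime power order. Arrange that $g_1$ has the least order among the $g_i$ with $\chi(g_i)\neq0$. For $i\geq2$, choose $c_i\in\Z$ with $\chi(g_i)=c_i\chi(g_1)$, taking $c_i=0$ if $\chi(g_i)=0$.

The elements $g_i-c_ig_1$ have the same orders as the $g_i$, so they generate a complement $G'\leq\ker\chi$ of $\langle g_1\rangle$. We have $[G:G']\leq p^\nu$ and $[G':G'\cap G_1]\leq[G:G_1]/p$. The claim follows by induction on the index.

By the pigeonhole principle, $f$ has correlation at least $e^{-L}$ with a polynomial phase on some coset of $G_2$. Extend the polynomial to $G$ using a projection onto $G_2$. The indicator function of the coset is an average of affine phases, and the lemma follows.
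\end{proof}

\subsection{Families of operators}
Let $\cN(G)$ be the set of pairs $g=(h,q)$, where $h\in G$ and $q:G\to\T$ is a polynomial of degree at most $2$, taken modulo constants. Such a pair defines, up to a unimodular scalar, the unitary operator
\[
gf(x):=e(q(x))f(x+h).
\]
Write $h_g:=h$ and $B_g(x,y):=\partial_x\partial_yq$, so that $B_g\in\Sym(G)$ and $q(\cdot+y)=q+B_g(y,\cdot)$ modulo constants. Composition of operators makes $\cN(G)$ a group, with
\[
gg'=\big(h+h',\,q+q'+B_{g'}(h,\cdot)\big)\qquad\text{for }g=(h,q),\ g'=(h',q').
\]
The map $\pi(g):=(h_g,B_g)$ is a homomorphism to $G\times\Sym(G)$. Its kernel is central, and we identify it with $\widehat G$. In particular, $\cN(G)$ is finite. Commutators are given by
\begin{equation}\label{eq:comm}
[g,g']:=gg'g^{-1}g'^{-1}=B_{g'}(h_g,\cdot)-B_g(h_{g'},\cdot)\in\widehat G.
\end{equation}

\begin{definition}
A set $\cB\subset\cN(G)$ is an \textit{$L$-family for $f$} if $|\cB|\geq e^{-L}|G|$, the elements $h_g$ for $g\in\cB$ are distinct, and there is a $1$-bounded $f'$ with $|\langle gf,f'\rangle|\geq e^{-L}$ for all $g\in\cB$.
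\end{definition}

A left translate $g_0\cB$ of an $L$-family is again an $L$-family, as one sees by replacing $f'$ with $g_0f'$. Families can also be restricted to subgroups.

\begin{lemma}\label{lem:restrict}
Let $\cB$ be an $L$-family for $f$, and let $G_1\leq G$ contain $h_g$ for all $g\in\cB$. Then, for some $x_0\in G$, the image of $\cB$ under the homomorphism
\[
R:\{g:h_g\in G_1\}\to\cN(G_1),\qquad R(h,q):=\big(h,q(x_0+\cdot)|_{G_1}\big),
\]
contains an $O(L)$-family for $f(x_0+\cdot)|_{G_1}$.
\end{lemma}
\begin{proof}
The inner product $\langle gf,f'\rangle$ is the average over $x_0$ of the corresponding inner products on $x_0+G_1$. For each $g\in\cB$, these have modulus at least $e^{-L}/2$ for at least an $e^{-L}/2$-proportion of the $x_0$. Now fix $x_0$ by averaging.
\end{proof}

The next lemma is our only source of polynomials. Its proof is the usual analysis of a Heisenberg group by means of a maximal isotropic subgroup.

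\begin{lemma}\label{lem:integrate}
Let $\Lambda$ be an abelian subgroup of $\cN(G)$ with $|\Lambda|\leq e^L|G|$ that contains an $L$-family for $f$. Then $f$ is $(5L,3)$-structured. If $B_g=0$ for all $g\in\Lambda$, then $f$ is $(5L,2)$-structured.
\end{lemma}
\begin{proof}
Choose an operator $T_g$ representing each $g\in\Lambda$. As $\Lambda$ is abelian, we have $T_gT_{g'}=e(\omega(g,g'))T_{g'}T_g$ for an alternating bilinear form $\omega:\Lambda^2\to\T$. Let $\Lambda_1$ be a maximal subgroup on which $\omega$ vanishes. Then $g\mapsto\chi_g:=\omega(\cdot,g)|_{\Lambda_1}$ induces an injection of $\Lambda/\Lambda_1$ into $\widehat{\Lambda_1}$.

The $T_g$ with $g\in\Lambda_1$ commute. After rescaling them to fix a common eigenvector, they form a representation of $\Lambda_1$. Let $f_\chi$ and $f'_\chi$ be the projections of $f$ and $f'$ to the eigenspace of $\chi\in\widehat{\Lambda_1}$. Each $T_g$ maps this eigenspace to that of $\chi+\chi_g$. Averaging first over each coset of $\Lambda_1$, we get from Parseval's identity that
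\[
e^{-4L}\leq\E_{g\in\Lambda}|\langle T_gf,f'\rangle|^2\leq\E_{g\in\Lambda/\Lambda_1}\sum_\chi\|f_\chi\|_2^2\|f'_{\chi+\chi_g}\|_2^2\leq\min\Big(\frac1{[\Lambda:\Lambda_1]},\ \max_\chi\|f_\chi\|_2^2\Big).
\]
So $G_1:=\{h_g:g\in\Lambda_1\}$ has index at most $e^{5L}$, and $\langle f,f_\chi\rangle\geq e^{-4L}$ for some $\chi$.

The function $f_\chi$ is an average of $1$-bounded functions. For each $(h,q)\in\Lambda_1$, the function $e(q)f_\chi(\cdot+h)$ is a unimodular constant times $f_\chi$. Hence, for each $x_0$, we can write $f_\chi(x_0+x)=c\,e(-P(x))$ for $x\in G_1$, with $0\leq c\leq1$. When $c\neq0$, the derivative $\partial_hP$ equals $-q(x_0+\cdot)$ up to a constant. Thus $P$ has degree at most $3$, or at most $2$ if all $B_g$ vanish. The pigeonhole principle now provides a suitable $x_0$.
\end{proof}

\begin{lemma}\label{lem:approxgroup}
Let $\cB$ be an $L$-family for $f$ with $|\pi(\cB)-\pi(\cB)|\leq e^L|G|$. Then there is a symmetric set $\cA\subset\cN(G)$ containing the identity, with $|\cA^j|\leq e^{O(jL)}|G|$ for all $j\geq1$, such that $\cA\cap\cB^{-1}\cB$ contains an $O(L)$-family for $f$.
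\end{lemma}
\begin{proof}
Put $\gamma:=e^{-2L}/2$. By Lemma~\ref{lem:CS}, for at least a $\gamma$-proportion of the pairs $g_1,g_2\in\cB$, the element $g=g_1^{-1}g_2$ satisfies $|\langle gf,f\rangle|\geq\gamma$. By Parseval's identity, each coset of $\widehat G$ contains at most $\gamma^{-2}$ elements with this property. So these quotients lie in a set of size at most $\gamma^{-2}e^L|G|$. By the Cauchy--Schwarz inequality, Theorem~\ref{thm:BSG} applies with $O(L)$ in place of $L$, and $g_0^{-1}\cB\cap\cA$ is the required family.
\end{proof}

These lemmas already yield the $U^3$-inverse theorem that we need.

\begin{corollary}\label{cor:U3}
If $\|f\|_{U^3(G)}\geq e^{-L}$, then $|\E_{x\in G}f(x)e(q(x))|\geq e^{-O(\nu L\log m)}$ for some polynomial $q:G\to\T$ of degree at most $2$.
\end{corollary}
\begin{proof}
Since $\|f\|_{U^3(G)}^8=\E_h\|\Delta_hf\|_{U^2(G)}^4$, the function $\Delta_hf$ has a Fourier coefficient of modulus at least $e^{-O(L)}$ for at least $e^{-O(L)}|G|$ values of $h$. So $f$ has an $O(L)$-family in the abelian subgroup $G\times\widehat G=\{g:B_g=0\}$. By Lemma~\ref{lem:approxgroup}, it has one whose difference set has size at most $e^{O(L)}|G|$. By Corollary~\ref{cor:PFR} and a translation, it has an $O(L\log m)$-family inside a subgroup of $G\times\widehat G$ of size at most $e^{O(L\log m)}|G|$. Now apply Lemmas~\ref{lem:integrate} and~\ref{lem:global}.
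\end{proof}

\subsection{Passing to an abelian subgroup}
To dispose of the commutators~\eqref{eq:comm}, we use the following lemma. Over a field it amounts to the linear bound for slice rank in terms of analytic rank~\cite{AKZ,CM}.

\begin{lemma}\label{lem:bilinear}
Let $\beta:\Lambda\times\Lambda\to H$ be a bilinear map of finite abelian groups. Suppose that $V_a:=\beta(a,\Lambda)$ has order at most $e^L$ for at least $e^{-L}|\Lambda|$ elements $a$. Then $\beta(\Lambda',\Lambda')\subset W$ for some $\Lambda'\leq\Lambda$ of index $e^{O(L)}$ and some $W\leq H$ of order $e^{O(L)}$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:cover}(1) to $V_a$ and $V_{a+s}$ for independent uniform $a,s\in\Lambda$, and then fix $s$. This gives $W$, $s$, and a set $A$ of density at least $e^{-O(L)}$ such that $|V_a|,|V_{a+s}|\leq e^L$ and $V_a\cap V_{a+s}\leq W$ for all $a\in A$. The kernel $\Lambda_1$ of $\beta(s,\cdot)$ has index at most $e^{2L}$. For $a\in A$ and $b\in\Lambda_1$, we have $\beta(a,b)=\beta(a+s,b)\in W$. Take $\Lambda':=\langle A\rangle\cap\Lambda_1$.
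\end{proof}

We also need a substitute for Baer's correspondence between groups of class two and Lie rings that involves no division by $2$. For $g=(h,q)$, put
\[
\rho_g(x):=q(x)-q(-x)-B_g(h,x).
\]
This function vanishes at $0$ and has vanishing second derivatives, so $\rho_g\in\widehat G$. Define
\[
\theta(g):=(h_g,B_g,\rho_g)\in G\times\Sym(G)\times\widehat G.
\]
The group on the right is abelian and is annihilated by $m$, and we regard $\widehat G$ as its third factor. The group law of $\cN(G)$ gives
\[
\rho_{gg'}-\rho_g-\rho_{g'}=2B_{g'}(h_g,\cdot)-B_{g'}(h_g,\cdot)-B_g(h_{g'},\cdot)=[g,g'].
\]
Consequently,
\begin{equation}\label{eq:theta}
\theta(g^{-1}g')=\theta(g')-\theta(g)-[g,g'].
\end{equation}
On any abelian subgroup of $\cN(G)$, the map $\theta$ is therefore a homomorphism. Its kernel is annihilated by $2$, since $\rho_\xi=2\xi$ for $\xi\in\widehat G$.

\begin{lemma}\label{lem:abelianize}
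If $f$ has an $L$-family $\cB$ with $|\pi(\cB)-\pi(\cB)|\leq e^L|G|$, then $f$ is $(O(L\log m),3)$-structured.
\end{lemma}
\begin{proof}
Put $L':=L\log(2m)$. Let $\cB_1\subset\cA$ be the family given by Lemma~\ref{lem:approxgroup}. All commutators of elements of $\cA$ lie in $\cU:=\cA^4\cap\widehat G$. The elements of $\cB_1$ are distinct modulo $\widehat G$, so $|\cU||\cB_1|\leq|\cA^5|$, and hence $|\cU|\leq e^{O(L)}$. By~\eqref{eq:theta},
\[
|\theta(\cB_1)-\theta(\cB_1)|\leq|\cA^2||\cU|\leq e^{O(L)}|\theta(\cB_1)|.
\]
Corollary~\ref{cor:PFR} now gives a subgroup $\Lambda$ with $|\Lambda|\leq e^{O(L')}|G|$, and a set $\Theta\subset\theta(\cB_1)$ of size at least $e^{-O(L')}|G|$ lying in a coset of $\Lambda$.

The formula~\eqref{eq:comm} defines a bilinear map $[\cdot,\cdot]$ on $G\times\Sym(G)\times\widehat G$ that ignores the third coordinate. For $a\in\Theta-\Theta$, the homomorphism $[a,\cdot]$ takes at most $|\cU|^2$ values on $\Theta$. It therefore takes at most $|\cU|^2|\Lambda|/|\Theta|\leq e^{O(L')}$ values on $\Lambda$. By Lemma~\ref{lem:bilinear}, we have $[\Lambda',\Lambda']\subset W$ for some $\Lambda'\leq\Lambda$ of index $e^{O(L')}$ and some $W\leq\widehat G$ of order $e^{O(L')}$. Let $G_1\leq G$ be the annihilator of $W$. Passing to a subgroup of index at most $|W|$, we may assume that all elements of $\Lambda'$ have first coordinate in $G_1$.

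Choose $\cB_2\subset\cB_1$ of size at least $e^{-O(L')}|G|$ with $\theta(\cB_2)$ in a single coset of $\Lambda'$. Fix $g_0\in\cB_2$, and put $\cB_3:=g_0^{-1}\cB_2\subset\cA^2$. By~\eqref{eq:theta}, we have $\theta(\cB_3)\subset\Lambda'-\cU$. Lemma~\ref{lem:restrict} yields an $O(L')$-family $\cB_4\subset R(\cB_3)$ for a function $f_1=f(x_0+\cdot)|_{G_1}$. The elements of $\cB_4$ commute, because $W$ vanishes on $G_1$. Moreover, $\theta\circ R=R'\circ\theta$ for the homomorphism
\[
R'(h,B,\rho):=\big(h,\ B|_{G_1\times G_1},\ (\rho+2B(x_0,\cdot))|_{G_1}\big).
\]
So $\theta(\cB_4)$ meets at most $|\cU|$ cosets of $R'(\Lambda')$. Keep the elements mapping to the most popular coset, and translate by the inverse of one of them. We obtain an $O(L')$-family $\cC$ for $f_1$ that contains the identity and is the image under $R$ of a subset of $\cA^4$. It generates an abelian group $\Gamma$ with $\theta(\Gamma)\leq R'(\Lambda')$.

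Write $\Gamma$ additively. The set $\theta(\cC)$ has density at least $e^{-O(L')}$ in $\theta(\Gamma)$. By Ruzsa's covering lemma, $\theta(\Gamma)=\theta(\cC-\cC+E)$ for some $E\subset\Gamma$ with $|E|\leq e^{O(L')}$. As the kernel of $\theta$ is annihilated by $2$, it follows that $2\cdot\Gamma=2\cdot(\cC-\cC+E)$. For each integer $u$ we have $u\cdot\cC\subset\cC+2\cdot\Gamma$, and so
\[
|\cC-u\cdot\cC|\leq|\cC-\cC+2\cdot(\cC-\cC)||E|\leq|\cA^{24}||E|\leq e^{O(L')}|\cC|.
\]
Thus Theorem~\ref{thm:dilates} applies to $\cC$, with no further factor of $\log m$. After a translation, $f_1$ has an $O(L')$-family in a subgroup of $\Gamma$ of size at most $e^{O(L')}|G_1|$. By Lemma~\ref{lem:integrate}, the function $f_1$ is $(O(L'),3)$-structured, and hence so is $f$.
\end{proof}

We can now complete the reduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $L:=3\nu\log m\log(1/\delta)\geq1$. We have $\E_a\|\Delta_af\|_{U^3(G)}^8\geq\delta^{16}$. So Corollary~\ref{cor:U3} gives a set $A\subset G$ of density at least $\delta^{16}/2$ and elements $g_a=(a,q_a)\in\cN(G)$ with $|\langle g_af,f\rangle|\geq e^{-O(L)}$ for all $a\in A$. Write $B_a:=B_{g_a}$.

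For $a,b\in A$, write $g_a^{-1}g_b=(b-a,q_{a,b})$. The bilinear form of $q_{a,b}$ is $B_b-B_a$. By Lemma~\ref{lem:CS},
\[
|\langle e(q_{a,b}),\Delta_{b-a}f\rangle|=|\langle g_a^{-1}g_bf,f\rangle|\geq e^{-O(L)}
\]
for at least $e^{-O(L)}|G|^2$ pairs $(a,b)$. For each $h$, apply Lemma~\ref{lem:CS} again to the phases $e(q_{a,b})$ coming from those pairs with $b-a=h$. One of these phases has correlation at least $e^{-O(L)}$ with an $e^{-O(L)}$-proportion of them. Let $N(h)$ be its bilinear form. A quadratic $q$ with bilinear form $B$ satisfies
\[
|\E_xe(q(x))|^2\leq\E_y|\E_xe(B(x,y))|=e^{-\rk B}.
\]
Hence $\rk(B_b-B_a-N(b-a))\ll L$ for at least $e^{-O(L)}|G|^2$ pairs $(a,b)\in A^2$.

Apply Theorem~\ref{thm:removal} to the corresponding triples $(b,-a,a-b)$, with $M_1(b):=B_b$, $M_2(-a):=-B_a$, and $M_3(-h):=-N(h)$, extended arbitrarily to $G$. Let $\Gamma_i$ be the graph of $a\mapsto M_i(a)|_{G_1\times G_1}-F_i(a)$, taken over $A$ when $i=1$. Then $\gamma_1+\gamma_2+\gamma_3=0$ has at least $e^{-O(L)}|G|^2$ solutions with $\gamma_i\in\Gamma_i$. By Fourier expansion and H\"older's inequality, the number of solutions is at most $\mathsf{E}^{1/4}|G|^{5/4}$, where $\mathsf{E}$ is the number of additive quadruples in $\Gamma_1$. So Theorem~\ref{thm:BSG} gives $A_1\subset A$ of size at least $e^{-O(L)}|G|$ such that the part of $\Gamma_1$ above $A_1$ has difference set of size at most $e^{O(L)}|G|$. We may assume that $A_1$ lies in a coset $a_0+G_1$.

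Translate $\{g_a:a\in A_1\}$ on the left by $(-a_0,0)$ and apply Lemma~\ref{lem:restrict}. This gives an $O(L)$-family for some $f_1=f(x_0+\cdot)|_{G_1}$. Its elements are pairs $(a-a_0,q_a')$, where $a\in A_1$ and $q_a'$ has bilinear form $B_a|_{G_1\times G_1}$.

Every symmetric bilinear form is the form of a quadratic: it is a symmetric $2$-cocycle, and abelian extensions by the divisible group $\T$ split. Applying this on $G_1/\ker F_1(a)$ gives a quadratic $r_a$ on $G_1$ with bilinear form $F_1(a)$ such that $e(r_a)$ has at most $e^{O(L)}$ nonzero Fourier coefficients. Expand the second factor of $e(q'_a)=e(q'_a-r_a)e(r_a)$ in characters. We see that, for suitable $\xi_a\in\widehat{G_1}$, the pairs $(a-a_0,q'_a-r_a+\xi_a)$ also form an $O(L)$-family for $f_1$. The image of this family under $\pi$ lies in a translate of the part of $\Gamma_1$ above $A_1$.

By Lemma~\ref{lem:abelianize}, the function $f_1$ is $(O(L\log m),3)$-structured, and hence so is $f$. Lemma~\ref{lem:global} then gives correlation at least $e^{-O(\nu L\log m)}=\delta^{O((\nu\log m)^2)}$.
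\end{proof}

\section{A Freiman--Ruzsa theorem with absolute constants}\label{sec:PFR}

We now prove an entropic form of Theorem~\ref{thm:dilates}. Write $\HH$ for Shannon entropy and $\II$ for mutual information. The \textit{Ruzsa distance} between $G$-valued random variables is
\[
d[X;Y]:=\HH(X'-Y')-\tfrac12\HH(X)-\tfrac12\HH(Y),
\]
where $X'$ and $Y'$ are independent copies of $X$ and $Y$. We use the following standard facts (see~\cite{GGMT1}). The distance is symmetric, obeys the triangle inequality, and satisfies $|\HH(X)-\HH(Y)|\leq2d[X;Y]$. If $d[X;X]=0$, then $X$ is uniform on a coset of a subgroup. If $X_0$ is a function of $X_1$ and also a function of $X_2$, then
\begin{equation}\label{eq:submod}
\HH(X_0)+\HH(X_1,X_2)\leq\HH(X_1)+\HH(X_2).
\end{equation}
For independent $X,Y,Z$, we have $\HH(X+Y)\geq\HH(X)$ and
\begin{equation}\label{eq:KV}
\HH(X+Y+Z)+\HH(Y)\leq\HH(X+Y)+\HH(Y+Z).
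\end{equation}
If $U_\Lambda$ is uniform on a subgroup $\Lambda$, then $\HH(X-U_\Lambda)=\HH(X\bmod\Lambda)+\log|\Lambda|$, whence
\begin{equation}\label{eq:quotient}
\HH(X\bmod\Lambda)\leq2d[X;U_\Lambda]\qquad\text{and}\qquad\log|\Lambda|\leq\HH(X)+2d[X;U_\Lambda].
\end{equation}

Fix $m\geq2$ with $mG=0$. A \textit{unit} will mean an element of $(\Z/m\Z)^\times$. Put $d^*[X]:=\E_ud[X;uX]$, where $u$ ranges over the units.

\begin{theorem}\label{thm:entropic}
For every $G$-valued random variable $X$, there is a subgroup $\Lambda\leq G$ with $d[X;U_\Lambda]\ll d^*[X]$.
\end{theorem}

Theorem~\ref{thm:dilates} follows by taking $X$ uniform on $A$. Indeed, then $d^*[X]\leq L$, so~\eqref{eq:quotient} bounds $|\Lambda|$ and shows that $X\bmod\Lambda$ takes some value with probability at least $e^{-O(L)}$.

As in~\cite{GGMT1,GGMT2}, we will try to decrease the distance by passing to sums or to fibres, and obtain nearly independent variables when both attempts fail. The difference is that we keep everything invariant under dilation. This lets us finish with a number of copies of $X$ that is independent of $m$. We start with a variant of the entropic Balog--Szemer\'edi--Gowers lemma in which one conditioning serves for all dilations.

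\begin{lemma}\label{lem:eBSG}
Let $Z_1,Z_2$ be $G$-valued random variables, and let $Z^z$ denote $Z_1$ conditioned on $Z_2=z$. For $z$ distributed as $Z_2$ and any unit $u$,
\[
\E_zd[Z^z;uZ^z]\leq3\II(Z_1;Z_2)+\HH(Z_1-uZ_2)+\HH(Z_1-Z_2)-\HH(Z_1)-\HH(Z_2).
\]
\end{lemma}
\begin{proof}
Write $I:=\II(Z_1;Z_2)$, and let $Z_1'$ be a conditionally independent copy of $Z_1$ given $Z_2$. The variable $D:=Z_1-uZ_1'$ is a function of $(Z_1,Z_1')$ and also of $(Z_1-uZ_2,Z_1'-Z_2)$. Together these pairs determine $(Z_1,Z_1',Z_2)$, which has entropy $2\HH(Z_1)+\HH(Z_2)-2I$. By~\eqref{eq:submod},
\[
\HH(D)\leq2I+\HH(Z_1-uZ_2)+\HH(Z_1-Z_2)-\HH(Z_2).
\]
The left-hand side in the lemma is $\HH(D\mid Z_2)-\HH(Z_1\mid Z_2)\leq\HH(D)-\HH(Z_1)+I$.
\end{proof}

An \textit{ensemble} $\bX=(X\mid W)$ is a $G$-valued random variable $X$ together with an auxiliary random variable $W$. Its \textit{members} are the conditional laws of $X$ given $W=w$, and we sample a member by sampling $w$. Put $\HH[\bX]:=\HH(X\mid W)$. Let $d[\bX;\bY]$ be the average distance between independently sampled members of $\bX$ and $\bY$. This also obeys the triangle inequality. Put $k(\bX):=d[\bX;\bX]$.

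We call $\bX$ \textit{invariant} if dilation by any fixed unit preserves the distribution of a random member. For example, if $u$ is a uniform unit independent of $X$, then $(uX\mid u)$ is invariant and $k((uX\mid u))=d^*[X]$. Since $-1$ is a unit, differences of independent invariant ensembles have the same entropy as sums.

Given independent copies $(X_i\mid W_i)$ of an invariant ensemble $\bX$, define
\[
\sigma\bX:=(X_1+X_2\mid W_1,W_2)\qquad\text{and}\qquad\varphi\bX:=(X_1\mid X_1+X_2,W_1,W_2).
\]
Both are invariant. Below, all entropies are understood to be conditioned on the auxiliary variables of all copies involved. With $h:=\HH[\bX]$ and $k:=k(\bX)$, we have
\begin{equation}\label{eq:fibring}
\HH[\sigma\bX]=h+k,\qquad\HH[\varphi\bX]=h-k,\qquad k(\sigma\bX)+k(\varphi\bX)\leq2k.
\end{equation}
The two identities follow from the definitions and the chain rule. For the inequality, put $S:=X_1+\dots+X_4$. Then $k(\sigma\bX)=\HH(S)-h-k$, while
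\[
k(\varphi\bX)+h-k=\HH(X_1+X_3\mid X_1+X_2,X_3+X_4)\leq\HH(X_1+X_3\mid S)=2(h+k)-\HH(S).
\]
Both $\sigma\bX$ and $\varphi\bX$ are within distance $3k/2$ of $\bX$. This follows from~\eqref{eq:KV} for the former, and by dropping the conditioning on $X_1+X_2$ for the latter.

\begin{lemma}\label{lem:decrement}
There is an absolute $c>0$ such that, for every invariant ensemble $\bX$, there is an invariant ensemble $\bY$ with $k(\bY)\leq(1-c)k(\bX)$ and $d[\bX;\bY]\ll k(\bX)$.
\end{lemma}
\begin{proof}
We may assume that $k>0$. Put $\ell:=2^{200}$ and $c:=2^{-\ell}\ell^{-3}$. For every word $w$ in $\sigma$ and $\varphi$ of length at most $\ell$, we have $d[\bX;w\bX]\ll k$. So we may assume that $k(w\bX)\geq(1-c)k$ for all such $w$. By~\eqref{eq:fibring}, the average of $k(w\bX)$ over the words of a given length is at most $k$. Hence $|k(w\bX)-k|\leq k/\ell^3$. If $w$ has $i$ letters $\sigma$ and $j$ letters $\varphi$, it follows that
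\begin{equation}\label{eq:words}
\big|\HH[w\bX]-h-(i-j)k\big|\leq k/\ell^2.
\end{equation}

Take independent copies $(X_\omega\mid W_\omega)$ of $\bX$ indexed by $\omega\in\{0,1\}^\ell$, and put
\[
S:=\sum_\omega X_\omega\qquad\text{and}\qquad T_j:=\sum_{\omega:\,\omega_j=1}X_\omega.
\]
Then $\HH(S)=\HH[\sigma^\ell\bX]$ and $\HH(T_j\mid S)=\HH[\varphi\sigma^{\ell-1}\bX]$. Consider the $2^{j-1}$ sums of the $X_\omega$ over the subcubes on which $\omega_1,\dots,\omega_{j-1}$ are fixed. These determine $S,T_1,\dots,T_{j-1}$, and conditioning $T_j$ on them gives the ensemble $\sigma^{j-1}\varphi\sigma^{\ell-j}\bX$. So~\eqref{eq:words} gives
\begin{equation}\label{eq:indep}
\HH(T_j\mid S,T_1,\dots,T_{j-1})\geq\HH(T_j\mid S)-2k/\ell^2\geq\HH(S)-3k.
\end{equation}

Let $S'$ and $S''$ be further independent copies of $\sigma^\ell\bX$. We claim that every linear combination $A=\sum_\omega n_\omega X_\omega$ with coefficients in $\Z/m\Z$ satisfies
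\begin{equation}\label{eq:combination}
D(A):=\HH(A+S')-\HH(S)\leq10k.
\end{equation}
Put $k':=k(\sigma^\ell\bX)\leq2k$. If each $n_\omega$ is zero or a unit, then $D(A)\leq k'$ by invariance, since adding independent summands does not decrease entropy. For any two linear combinations $A$ and $A'$, apply~\eqref{eq:submod} to the pairs $(A,A'+S')$ and $(A+S'',A'+S'-S'')$. This gives
\[
\HH(A+A'+S')+\HH(S'')\leq\HH(A+S'')+\HH(A'+S'-S'').
\]
Bounding the last term by~\eqref{eq:KV}, we obtain $D(A+A')\leq D(A)+D(A')+k'$. By the Chinese remainder theorem, every residue modulo $m$ has the form $u+u'$ or $u+u'+1$ with $u$ and $u'$ units. So a general $A$ is a sum of three combinations of the first kind, and $D(A)\leq5k'$. This proves~\eqref{eq:combination}.

Now let $u_1,\dots,u_\ell$ be uniform units, independent of each other and of everything else. We condition on these as well. Put
\[
a_t:=\HH(u_1T_1+\dots+u_tT_t\mid S).
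\]
By symmetry, any other $t$ indices give the same value. We have $a_t\geq\HH(T_t\mid S,T_1,\dots,T_{t-1})$, so~\eqref{eq:indep} and~\eqref{eq:combination} give $\HH(S)-3k\leq a_t\leq\HH(S)+10k$. Hence $a_{2t}-a_t\leq13k/200$ for some power of two $t\leq\ell/2$. Put
\[
Z_1:=\sum_{j\leq t}u_jT_j\qquad\text{and}\qquad Z_2:=\sum_{t<j\leq2t}u_jT_j.
\]
Summing the first inequality of~\eqref{eq:indep} over $t<j\leq2t$ gives $\II(Z_1;Z_2\mid S)\leq2k/\ell$. Also, $\HH(Z_1-uZ_2\mid S)=a_{2t}$ for every unit $u$.

Let $Z$ be a random member of the ensemble obtained by conditioning $Z_1$ on $Z_2$, $S$, the $u_j$, and the $W_\omega$. By Lemma~\ref{lem:eBSG},
\[
\E d^*[Z]\leq6k/\ell+2(a_{2t}-a_t)\leq k/6.
\]
By~\eqref{eq:combination} and the bound $\HH(Z_1\mid Z_2,S)\geq\HH(S)-4k$, we also have $\E d[\sigma^\ell\bX;Z]\leq12k$. By Markov's inequality, some member $Z$ has $d^*[Z]\leq k/2$ and $d[\sigma^\ell\bX;Z]\leq36k$. Take $\bY:=(uZ\mid u)$. Then $k(\bY)\leq k/2$, and the invariance of $\sigma^\ell\bX$ gives $d[\sigma^\ell\bX;\bY]\leq36k$.
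\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropic}]
Iterate Lemma~\ref{lem:decrement}, starting from $\bX_0:=(uX\mid u)$. This gives invariant ensembles $\bX_j$ with $k(\bX_j)\leq(1-c)^jd^*[X]$. By invariance and the triangle inequality, $d[X;\bX_j]=d[\bX_0;\bX_j]\ll d^*[X]$. The triangle inequality also shows that a random member $Y$ of $\bX_j$ has $\E d[Y;Y]\leq2k(\bX_j)$. By Markov's inequality, there are members $Y_j$ with $d[X;Y_j]\ll d^*[X]$ and $d[Y_j;Y_j]\to0$. Any limit point of their laws is uniform on a coset of a subgroup with the required property.
\end{proof}

\section{Covering intersections of random subgroups}\label{sec:cover}

The argument in this section is that of Green and Peluse~\cite[Section~3]{GP}. The uniform distribution on a subgroup is invariant under dilation by units, which allows us to use Theorem~\ref{thm:entropic} in it and obtain absolute constants.

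\begin{lemma}\label{lem:cover}
There is an absolute $\eta>0$ with the following property. Let $V$ be a random subgroup of a finite abelian group $G$, let $X$ be a uniformly random element of $V$, and put $h:=\HH(X)$. Then some subgroup $W$ satisfies $|W|\leq e^{h/\eta}$ and $\PP(V\leq W)\geq\frac12e^{-h/\eta}$.
\end{lemma}
\begin{proof}
We induct on the least $j\geq0$ with $(1-\eta)^jh\leq\frac12\log2$. If $j=0$, then $\E\log|V|\leq h\leq\frac12\log2$, and we can take $W=0$.

Otherwise, let $X_1,X_2$ be conditionally independent copies of $X$ given $V$, and put $I:=\II(X_1;X_2)$. Let $X^z$ be $X_1$ conditioned on $X_2=z$. It is a uniformly random element of the random subgroup $V^z$ obtained by conditioning $V$ on the same event. For every unit $u$, the variable $X_1-uX_2$ has the same law as $X$. So Lemma~\ref{lem:eBSG} and Theorem~\ref{thm:entropic} give subgroups $\Lambda_z$ with $2\E_zd[X^z;U_{\Lambda_z}]\leq C_0I$, for an absolute $C_0$.

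Put $h_z:=\HH(X^z\bmod\Lambda_z)$ and $c_0:=1/(C_0+1)$. By~\eqref{eq:quotient},
\[
\E_zh_z\leq\min(C_0I,h-I)\leq(1-c_0)h\qquad\text{and}\qquad\E_z\log|\Lambda_z|\leq h/c_0.
\]
Also $\E_z\log(1/\PP(X_2=z))=h$. With $\eta:=c_0^2/3$, it follows that some $z$ satisfies
\begin{equation}\label{eq:choosez}
h_z+\eta\log|\Lambda_z|+\eta\log\frac1{\PP(X_2=z)}\leq(1-\eta)h.
\end{equation}
Apply the inductive hypothesis to the image of $V^z$ in $G/\Lambda_z$, and let $W$ be the preimage of the resulting subgroup. Then $|W|\leq|\Lambda_z|e^{h_z/\eta}$ and $\PP(V\leq W)\geq\frac12\PP(X_2=z)e^{-h_z/\eta}$. Both required bounds follow from~\eqref{eq:choosez}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Part (2) follows from part (1) by taking annihilators. We may also assume that $Z$ is constant, by treating separately each value of $Z$ given which $\cE$ has probability at least $e^{-L}/2$. These values account for at least half of $\PP(\cE)$.

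Let $A$ be the set of $x$ with $\PP(x\in V\text{ and }|V|\leq e^L)\geq e^{-2L}/2$, so that $|A|\leq2e^{3L}$. By independence,
\[
\PP(\cE\text{ and }V\cap V'\not\subset A)\leq\tfrac12e^{-2L}\sum_x\PP(x\in V'\text{ and }|V'|\leq e^L)\leq\tfrac12e^{-L}.
\]
So, with probability at least $e^{-L}/2$, the event $\cE$ holds and $V\cap V'\subset A$. Condition on this, and apply Lemma~\ref{lem:cover} to $V\cap V'$, for which $h\leq\log|A|\ll L$.
\end{proof}

\section{Finishing the proof}\label{sec:finish}

To complete the proof of Theorem~\ref{thm:main}, it remains to prove Theorem~\ref{thm:removal}. Following the strategy of~\cite[Section~4]{GP}, we attach a subgroup to each entry of a triple, and use these subgroups to split $c_t$ into three parts. Subgroups of $G$ need not have complements, and forms on them need not extend, so we work only with sums and intersections of kernels.

Call a subgroup of $G$ \textit{large} if it has index $e^{O(L)}$, and a set of triples \textit{dense} if it has at least $e^{-O(L)}|G|^2$ elements. We will pass to smaller subgroups and sets only a bounded number of times. The letters $i,j,k$ will denote $1,2,3$ in some order.

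\begin{lemma}\label{lem:kernels}
Under the hypotheses of Theorem~\ref{thm:removal}, there are large subgroups $X_i(a)$, for $1\leq i\leq3$ and $a\in G$, and a dense set $\cT_1\subset\cT$ such that $c_t$ vanishes on
\[
X_i(a_i)\times\big(X_j(a_j)\cap X_k(a_k)\big)
\]
for all $t\in\cT_1$ and all orderings $i,j,k$.
\end{lemma}
\begin{proof}
Read indices modulo $3$. Write $a\sim_ib$ if $\cT$ contains the triple with $i$th entry $a$ and $(i+1)$st entry $b$, and put $\mu_i(a):=\PP_{b\in G}(a\sim_ib)$. Choose triples $t=(a_1,a_2,a_3)$ and $t'=(a_1',a_2',a_3')$ and elements $b_1,b_2,b_3\in G$ independently and uniformly. Let $\cE$ be the event that $t,t'\in\cT$ and that $a_i\sim_ib_i$ and $a_i'\sim_ib_i$ for each $i$.

For each $i$, the probability that $t\in\cT$ and $\mu_i(a_i)<e^{-L}/4$ is at most $e^{-L}/4$. So the Cauchy--Schwarz inequality gives
\[
\PP(\cE)\geq\big(\E_t1_{\cT}(t)\mu_1(a_1)\mu_2(a_2)\mu_3(a_3)\big)^2\geq(e^{-L}/4)^8.
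\]
Put $s_i:=a_i'-a_i$ and $z_i:=-a_i-b_i$. Note that $t$, $t'$, and $z=(z_1,z_2,z_3)$ are independent. Define
\[
N_i:=M_{i+2}(z_i)-M_{i+2}(z_i-s_i),\qquad R_i:=M_i(a_i')-M_i(a_i)-N_i,
\]
and $N:=N_1+N_2+N_3$, so that
\begin{equation}\label{eq:shift}
c_{t'}-c_t=R_1+R_2+R_3+N.
\end{equation}
On $\cE$, each $R_i$ is the difference of the forms attached to two triples in $\cT$. Thus $\rk R_i\leq2L$, and so $\rk N\leq8L$.

The form $R_i$ is determined by $(a_i,a_i',z)$. Given these variables, the subgroups
\[
V_i:=\ker R_i\cap\ker c_t\qquad\text{and}\qquad V_i':=\ker R_i\cap\ker c_{t'}
\]
are independent. Apply Theorem~\ref{thm:cover}(2) for $i=1,2,3$ in turn, shrinking the event each time. We obtain large subgroups $Y_i=Y_i(a_i,a_i',z)$ and an event $\cE'\subset\cE$ of probability at least $e^{-O(L)}$ on which $Y_i\leq V_i+V_i'\leq\ker R_i$ for all $i$.

Suppose that $\cE'$ holds and that $y\in Y_j\cap Y_k\cap\ker N$. By~\eqref{eq:shift}, we have $c_t(x,y)=c_{t'}(x,y)$ for all $x\in\ker R_i$. So $c_t(\cdot,y)$ vanishes on both $V_i$ and $V_i'$, and hence on $Y_i$.

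Finally, fix values of $s=(s_1,s_2,s_3)$ and $z$ for which $\cE'$ holds for a dense set $\cT_1$ of triples $t$. This also fixes $N$. Take $X_i(a):=Y_i(a,a+s_i,z)\cap\ker N$.
\end{proof}

For $t\in\cT_1$, abbreviate $X_i(a_i)$ to $X_i$. Define a bilinear map $F^t_{ijk}$ on $(X_i+X_j)\times(X_i+X_k)$ by
\[
F^t_{ijk}(x+x',y+y'):=c_t(x',y')\qquad\text{for }x,y\in X_i,\ x'\in X_j,\ y'\in X_k.
\]
This is well-defined, since $c_t$ vanishes on $(X_i\cap X_j)\times X_k$ and on $X_j\times(X_i\cap X_k)$. It vanishes when either argument lies in $X_i$, and it satisfies
\begin{equation}\label{eq:transpose}
F^t_{ijk}(x,y)=F^t_{ikj}(y,x).
\end{equation}
The next lemma will show that this map can be made to depend only on $a_i$.

\begin{lemma}\label{lem:compare}
For every dense $\cT_2\subset\cT_1$, there are a large subgroup $Y$ and at least $e^{-O(L)}|G|^3$ pairs $(t,t')\in\cT_2^2$ with $a_1=a_1'$ for which $F^t_{123}$ and $F^{t'}_{132}$ are defined and equal on $Y\times Y$. The same holds with the indices permuted.
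\end{lemma}
\begin{proof}
The pairs of triples with the same first entry are parametrized by $(a,b,s)\in G^3$ via
\[
t=(s-a-b,\ a,\ b-s)\qquad\text{and}\qquad t'=(s-a-b,\ b,\ a-s).
\]
With $D_s(a):=M_2(a)-M_3(a-s)$, we have $c_t-c_{t'}=D_s(a)-D_s(b)$.

Choose $a,b,s,z\in G$ independently and uniformly. Let $\cE$ be the event that both $(a,b,s)$ and $(a,z,s)$ parametrize pairs in $\cT_2^2$. Two applications of the Cauchy--Schwarz inequality give $\PP(\cE)\geq(|\cT_2|/|G|^2)^4$. On $\cE$, the forms $R:=D_s(a)-D_s(z)$ and $R':=D_s(b)-D_s(z)$ have rank at most $4L$. Put
\[
V:=X_2(a)\cap X_3(a-s)\cap\ker R\qquad\text{and}\qquad V':=X_2(b)\cap X_3(b-s)\cap\ker R'.
\]
On $V\times V'$, we have $F^t_{123}=c_t$, $F^{t'}_{132}=c_{t'}$, and $c_t-c_{t'}=R-R'=0$. So, when $\cE$ holds, the two maps agree on $(X_1+V)\times(X_1+V')$, where $X_1=X_1(s-a-b)$.

Since $V$ does not involve $b$ and $V'$ does not involve $a$, each of them is independent of $X_1$. Two applications of Theorem~\ref{thm:cover}(2) give a large $Y$ such that, with probability at least $e^{-O(L)}$, the event $\cE$ holds and $Y\leq(X_1+V)\cap(X_1+V')$.
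\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Apply Lemma~\ref{lem:compare} to $\cT_1$. For each first entry $a$ that occurs, choose the $t'$ with first entry $a$ that belongs to the most pairs, and put $F_1(a):=F^{t'}_{132}|_{Y\times Y}$. Then $F^t_{123}=F_1(a_1)$ on $Y\times Y$ for all $t$ in a dense set $\cT_2\subset\cT_1$.

Apply the lemma again to $\cT_2$, keep the second members of the resulting pairs, and intersect $Y$ with the new subgroup. We now have $F^t_{123}=F^t_{132}=F_1(a_1)$ on $Y\times Y$ for a dense set of $t$. Repeat these steps for the indices $2$ and $3$. We arrive at a large subgroup $Y$ and a dense set $\cT_3\subset\cT_1$ such that
\[
F^t_{ijk}=F_i(a_i)\quad\text{on }Y\times Y
\]
for all $t\in\cT_3$ and all orderings $i,j,k$. By~\eqref{eq:transpose}, the forms $F_i(a_i)$ that occur here are symmetric. They have rank $O(L)$, since $\ker F_i(a_i)$ contains $Y_i:=Y\cap X_i(a_i)$. Set $F_i(a):=0$ for all other $a$.

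For $t\in\cT_3$, consider the form
\[
c_t^*:=c_t-F_1(a_1)-F_2(a_2)-F_3(a_3)
\]
on $Y\times Y$. On $Y_j\times Y_k$ we have $F_i(a_i)=c_t$ and $F_j(a_j)=F_k(a_k)=0$, so $c_t^*$ vanishes there.

The entries of a uniformly random triple are pairwise independent. Three applications of Theorem~\ref{thm:cover}(2) therefore give a large subgroup $G_1$ that lies in $Y_1+Y_2$, $Y_1+Y_3$, and $Y_2+Y_3$ for a dense set of $t\in\cT_3$. For such $t$, the form $c_t^*$ vanishes on $Y_1\times G_1$ and on $Y_2\times G_1$. Hence it vanishes on $G_1\times G_1$, and restricting the $F_i$ to $G_1$ completes the proof.
\end{proof}

\section{A lower bound for the exponent}\label{sec:lower}

We end by proving Theorem~\ref{thm:lower}. In the manner of Viola and Wigderson~\cite{VW}, we bound all cubic correlations by a quantity that is multiplicative under tensor products.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
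Put $\lambda:=\lfloor\sqrt m\rfloor$. For $f$ on a finite abelian group, define $S_f(h,k,l):=\E_x\Delta_h\Delta_k\Delta_lf(x)$ and
\[
N(f):=\E_{h,k,l}S_f(h,k,\lambda l)\overline{S_f(\lambda h,k,l)}.
\]
If $P$ has degree at most $3$, then $\partial_h\partial_k\partial_lP$ is a constant depending trilinearly on $h,k,l$. Hence $N(fe(P))=N(f)$.

If $F$ and $F'$ have nonnegative Fourier coefficients, then $\E_lF(\lambda l)\overline{F'(l)}\geq\E F\cdot\E F'$. The function $S_f(h,k,\cdot)$ has nonnegative Fourier coefficients, and its mean is $w_k(h):=|\E_x\Delta_h\Delta_kf(x)|^2$. The function $w_k$ has nonnegative Fourier coefficients as well. Therefore
\[
N(f)\geq\E_{h,k}w_k(h)w_k(\lambda h)\geq\E_k\big(\E_hw_k(h)\big)^2\geq\|f\|_{U^3}^{16}\geq|\E_xf(x)|^{16}.
\]
It follows that $|\E_xf(x)e(P(x))|\leq N(f)^{1/16}$ for every $P$ of degree at most $3$. Both $N$ and the $U^4$-norm are multiplicative under tensor products. So it suffices to find a $1$-bounded $f$ on $\Z/m\Z$ with $\|f\|_{U^4}\geq\frac1{10}$ and $N(f)\ll m^{-1/2}$.

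Write $\langle x\rangle$ for the representative of $x\in\Z/m\Z$ in $(-m/2,m/2]$. Let $I:=\{x:0\leq\langle x\rangle\leq m/10\}$, and put $f_\alpha(x):=1_I(x)e(\alpha\langle x\rangle^3)$ for $\alpha\in[0,1]$. Every cube with vertices in $I$ lifts to a cube in $\Z$. Thus $\|f_\alpha\|_{U^4}=\|1_I\|_{U^4}\geq\frac1{10}$, and
\[
S_{f_\alpha}(h,k,l)=S_{1_I}(h,k,l)\,e\big(-6\alpha\langle h\rangle\langle k\rangle\langle l\rangle\big).
\]
Consequently, $\int_0^1N(f_\alpha)\,d\alpha$ is at most the probability that $k=0$ or that the integer vectors $v_h:=(\langle h\rangle,\langle\lambda h\rangle)$ and $v_l$ are linearly dependent.

These vectors lie in the lattice $\{(a,b)\in\Z^2:b\equiv\lambda a\pmod m\}$. Its nonzero elements have length at least $\sqrt m/2$: if $0<|a|<\sqrt m/2$, then $\lambda\leq|\lambda a|<m/2$ and so $|b|\geq\lambda$, while if $a=0$ then $|b|\geq m$. A line through the origin therefore contains $O(\sqrt m)$ of the $m$ vectors $v_l$. The probability in question is thus $O(m^{-1/2})$, and some $f_\alpha$ has the required properties.
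\end{proof}

\end{document}
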